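\documentclass{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Five-manifolds with Ricci curvature pinched by the maximal sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In \cite{GX12}, Gu and Xu conjectured that a compact simply connected manifold of dimension $n\geq4$ with $Ric>\frac35(n-1)K_{\max}$ is diffeomorphic to a sphere. We prove this for $n=5$, with $\frac73$ in place of the conjectured constant $\frac{12}5$. The hypothesis allows negative isotropic curvature, and the proof rests on a new index estimate for harmonic two-spheres.
\end{abstract}

\section{Introduction}

\subsection{The Ricci pinching condition}

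Let $(M,g)$ be a Riemannian manifold of dimension $n\geq4$. Our sign convention is that $R_{1212}$ is the sectional curvature of an orthonormal pair $\{e_1,e_2\}$. We write $K_{\max}(x)$ for the largest sectional curvature at $x$, and consider the pointwise condition
\begin{equation}\label{pinch}
Ric>\delta(n-1)K_{\max}.
\end{equation}
The Cayley plane has $K_{\max}=4$ and $Ric=36$, so no sphere theorem can hold in all dimensions with $\delta<\frac35$. Gu and Xu \cite{GX12} conjectured that a compact manifold satisfying (\ref{pinch}) with $\delta=\frac35$ is diffeomorphic to a spherical space form, and in particular to $S^n$ if it is simply connected.

Recall that $M$ has positive isotropic curvature (PIC) if
\[
R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}>0
\]
for all orthonormal four-frames. The inequality $Ric>(n-\frac52)K_{\max}$ implies PIC, and no smaller constant does (Remark \ref{rem pic}). Thus the conjectured hypothesis implies PIC for $n=4$, but not for any $n\geq5$.

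\subsection{Basic facts regarding harmonic two-spheres}

Let $u:S^2=\mathbb C\cup\{\infty\}\to M$ be a nonconstant harmonic map, and write $z=x+iy$. Such a map is weakly conformal. The second variation of the energy is the quadratic form
\begin{equation}\label{index form}
I(s)=\int_{\mathbb C}\Big(|\nabla_xs|^2+|\nabla_ys|^2-R(u_x,s,u_x,s)-R(u_y,s,u_y,s)\Big)\,dx\,dy
\end{equation}
on sections of $u^*TM$. Its index is the Morse index of $u$. By density, the index may be computed with Lipschitz sections. We use the following existence theorem.

\begin{theorem}[\cite{SU81}, \cite{MM88}]\label{thm existence}
If $M$ is compact and $\pi_k(M)\neq0$ for some $k\geq2$, then there is a nonconstant harmonic map $S^2\to M$ of Morse index at most $k-2$.
\end{theorem}

\subsection{Micallef--Moore's method of holomorphic sections}

Micallef and Moore \cite{MM88} showed that, under PIC, isotropic holomorphic sections of $u^*TM\otimes\mathbb C$ give negative directions of $I$. They concluded that a compact simply connected PIC manifold is homeomorphic to a sphere. Chow and Wang \cite{CW26} recently improved their index bound to the sharp value $n-3$.

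The length of a holomorphic section can vary greatly over the sphere. The section may therefore concentrate exactly where an isotropic curvature is negative, and positivity in the other directions cannot be used to compensate. This is the difficulty in going beyond PIC.

\subsection{Some related results on curvature pinching}

Using Brendle's convergence theorem for the Ricci flow \cite{Br08}, Xu and Gu \cite{XG12} proved that a compact manifold with $Ric>(n-\frac{11}5)K_{\max}$ is diffeomorphic to a spherical space form. Scalar curvature versions are given in \cite{GX12}. In dimension five their constant is $\frac{14}5$. The PIC theory, for which see \cite{MM88}, \cite{Br19} and \cite{BT26}, applies down to $\frac52$. The conjecture asks for $\frac{12}5$.

The Bochner technique goes further, but only for real homology. Wan \cite{Wan12} showed that a compact manifold of dimension four or five with sectional curvatures in $[\underline k,\bar k]$ and $Ric>\frac13(5\bar k-2\underline k)$ has vanishing intermediate Betti numbers. Recent vanishing theorems under upper curvature bounds are due to Li, Matinpour and Petersen \cite{LMP26}. There are infinitely many simply connected rational homology five-spheres, for instance the connected sums of copies of $SU(3)/SO(3)$. So the remaining task in dimension five is to exclude torsion in $H_2$.

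\subsection{Main result}

\begin{theorem}\label{thm main}
Let $(M,g)$ be a compact connected manifold of dimension five with $Ric\geq\frac73K_{\max}>0$ at every point. Then the universal cover of $M$ is diffeomorphic to $S^5$.
\end{theorem}

Since $Ric\leq4K_{\max}$, the inequality $Ric>\frac{12}5K_{\max}$ forces $K_{\max}>0$. Hence Theorem \ref{thm main} settles the conjecture for simply connected five-manifolds. We do not prove that the deck group acts linearly, and we do not reach the conjectured constant for $n\geq6$.

Theorem \ref{thm main} follows from an index estimate that holds in all dimensions. For an orthonormal pair $\{e_1,e_2\}$, put
\[
|R(e_1,e_2)|=\Big(\sum_{p,q=1}^nR_{12pq}^2\Big)^{1/2}.
\]
For $1\leq d\leq n$, let $\Lambda_d(e_1,e_2)$ be the sum of the $d$ smallest eigenvalues of the quadratic form
\[
v\mapsto R(e_1,v,e_1,v)+R(e_2,v,e_2,v)
\]
on the whole tangent space. In particular, $\Lambda_n(e_1,e_2)=Ric_{11}+Ric_{22}$.

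\begin{theorem}\label{thm index}
Suppose that, for some $1\leq d\leq n$,
\begin{equation}\label{cond}
\Lambda_d(e_1,e_2)>\sqrt d\,|R(e_1,e_2)|
\end{equation}
for every orthonormal pair in $TM$. Then every nonconstant harmonic map $S^2\to M$ has Morse index at least $n-d+1$.
\end{theorem}

Together with Theorem \ref{thm existence}, this gives the following.

\begin{corollary}\label{cor homotopy}
If $M$ is compact and satisfies (\ref{cond}), then $\pi_k(M)=0$ for $2\leq k\leq n-d+2$. In particular, $\pi_2(M)=0$ if $Ric_{11}+Ric_{22}>\sqrt n\,|R(e_1,e_2)|$ for every orthonormal pair.
\end{corollary}

The constant $\sqrt n$ is asymptotically optimal. Indeed, $\mathbb{CP}^{n/2}$ with holomorphic sectional curvature $4$ has $Ric=n+2$ and $\max|R(e_1,e_2)|=2\sqrt{n+6}$, while $\pi_2\neq0$.

The proof of Theorem \ref{thm index} consists of three steps.
\begin{enumerate}
\item We choose a weight $\eta=e^w$, where $V=-\Delta w$ is positive and comparable to $\Lambda_d$.
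\item We construct an orthonormal frame $s_1,\dots,s_n$ of $u^*TM$ whose $\eta^2$-weighted energy is bounded by the curvature, with an explicit constant and no smallness assumption.
\item We sum $I$ over the sections $\eta s_j$. They all have the same length, so only sums of eigenvalues appear.
\end{enumerate}

Summing the second variation over a family of fields goes back to Lawson and Simons \cite{LS73}. The weight is of the type used by Aharonov and Casher \cite{AC79}, and the linear estimate in Step 2 is a real two-dimensional form of H\"ormander's estimate \cite{Ho65}. For line bundles, related test functions give bounds for magnetic eigenvalues; see \cite{EKP16} and \cite{CLPS23}. Frames controlled by a small curvature are provided by Uhlenbeck's theorem \cite{Uh82}. The new point is that the linear constant survives for non-abelian connections of any size. We obtain this by deforming the connection to an almost flat one in many small steps, each of which satisfies the same linear estimate.

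Section 2 collects some formulas for connections on a disc. Section 3 constructs the frame. Section 4 proves Theorems \ref{thm index} and \ref{thm main}.

\section{Some formulas related to connections on a disc}

Let $D=\{|z|\leq r_0\}\subset\mathbb C$, and let $E\to D$ be a Euclidean vector bundle of rank $n$. All connections are metric and smooth up to the boundary. Indices $i=1,2$ refer to the coordinates $x,y$, and integrals are taken with respect to $dx\,dy$.

We give $\mathfrak{so}(E)$ the Hilbert--Schmidt norm, and write $\nabla$ also for the induced connection on it. The curvature is the section $F=[\nabla_1,\nabla_2]$ of $\mathfrak{so}(E)$.

Let $a=a_1dx+a_2dy$ be a one-form with values in $\mathfrak{so}(E)$, and put $|a|^2=|a_1|^2+|a_2|^2$. The curvature of $\nabla+\tau a$ is
\begin{equation}\label{curv change}
F+\tau(\nabla_1a_2-\nabla_2a_1)+\tau^2[a_1,a_2],\qquad\text{and}\qquad|[a_1,a_2]|\leq2|a_1||a_2|\leq|a|^2.
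\end{equation}

Parallel transport of an orthonormal basis along the rays from $0$ gives a smooth orthonormal frame, which we call the radial frame. In it, $\nabla=d+A$ with
\begin{equation}\label{radial}
A(z)=\Big(\int_0^1tF(tz)\,dt\Big)(x\,dy-y\,dx),\qquad\text{so that}\qquad|A|\leq\frac{r_0}2\sup_D|F|.
\end{equation}

Now let $w$ be a smooth function on $D$, and put $\eta=e^w$, $V=-\Delta w$ and $w_i=\partial_iw$. Let $\xi$ be a smooth section of $\mathfrak{so}(E)$ that vanishes on $\partial D$, and set
\[
b_i=\nabla_i\xi+2w_i\xi,\qquad L\xi=-\sum_i\big(\nabla_i\nabla_i\xi+2w_i\nabla_i\xi\big)+2V\xi.
\]
Differentiating $b_i$ gives
\begin{equation}\label{div}
\nabla_1b_1+\nabla_2b_2=-L\xi.
\end{equation}
Moreover,
\[
|b|^2=|\nabla\xi|^2+2\langle dw,d|\xi|^2\rangle+4|dw|^2|\xi|^2.
\]
Multiply this by $\eta^2$ and integrate the middle term by parts, using $\mathrm{div}(\eta^2\nabla w)=\eta^2(2|dw|^2-V)$. The terms containing $|dw|^2$ cancel, and we obtain
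\begin{equation}\label{energy}
\int_D\eta^2|b|^2=\int_D\eta^2\big(|\nabla\xi|^2+2V|\xi|^2\big)=\int_D\eta^2\langle L\xi,\xi\rangle.
\end{equation}
The curvature of the connection does not enter (\ref{div}) or (\ref{energy}).

\section{Construction of a frame with small energy}

\subsection{Definitions of the weighted norms}

Throughout this section we fix $D$ and $w$, and assume that $V=-\Delta w>0$ on $D$. Let $V_{\min}=\min_DV$. For an $\mathfrak{so}(E)$-valued one-form $a$ and a section $G$ of $\mathfrak{so}(E)$, define
\[
\|a\|^2=\int_D\eta^2|a|^2,\qquad\|G\|_*^2=\int_D\eta^2\frac{|G|^2}{2V}.
\]
These norms do not depend on a connection. Our goal is the following theorem.

\begin{theorem}\label{thm frame}
Let $\nabla$ be a connection on $E$ with curvature $F$. For every $\varepsilon>0$ there is a smooth orthonormal frame $s_1,\dots,s_n$ of $E$ such that
\[
\sum_{j=1}^n\int_D\eta^2|\nabla s_j|^2\leq\int_D\eta^2\frac{|F|^2}{2V}+\varepsilon.
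\]
\end{theorem}

\subsection{Elementary lemmas}

Given a connection $\nabla$ with curvature $F$, consider the Dirichlet problem
\begin{equation}\label{dirichlet}
L\xi=F\ \text{ in }D,\qquad\xi=0\ \text{ on }\partial D.
\end{equation}
The operator $L$ is symmetric with respect to the weight $\eta^2$, and it is coercive by (\ref{energy}). So (\ref{dirichlet}) has a unique solution, which is smooth up to the boundary. With $b$ as in Section 2, we define
\[
a(\nabla)=-b_2\,dx+b_1\,dy.
\]

\begin{lemma}\label{lem linear}
The form $a=a(\nabla)$ satisfies $\nabla_1a_2-\nabla_2a_1=-F$ and $\|a\|\leq\|F\|_*$.
\end{lemma}

\noindent\textit{Proof.} The first statement is (\ref{div}). By (\ref{energy}) and the Cauchy--Schwarz inequality,
\[
\|a\|^2=\int_D\eta^2\langle F,\xi\rangle\leq\|F\|_*\Big(\int_D2V\eta^2|\xi|^2\Big)^{1/2}\leq\|F\|_*\|a\|.
\]
This gives the second statement. $\hfill\square$

\begin{lemma}\label{lem sup}
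For each $m>0$ there is a constant $C_0=C_0(D,w,n,m)$ such that every connection with $\sup_D|F|\leq m$ satisfies $\sup_D|a(\nabla)|\leq C_0\sup_D|F|$.
\end{lemma}

\noindent\textit{Proof.} Put $\mu=\sup_D|F|$. Below, $C$ denotes constants that depend only on $D,w,n,m$. At an interior maximum of $|\xi|^2$ we have
\[
0\geq\frac12\Delta|\xi|^2+\langle dw,d|\xi|^2\rangle=|\nabla\xi|^2+\langle2V\xi-F,\xi\rangle.
\]
Hence $|\xi|\leq\mu/(2V_{\min})$ on $D$.

Let $\beta=\nabla\xi$. By (\ref{energy}) and Lemma \ref{lem linear}, $\|\beta\|_{L^2}\leq C\mu$. In the radial frame, $\beta$ is a matrix-valued one-form satisfying
\begin{align*}
\partial_1\beta_2-\partial_2\beta_1&=[F,\xi]-[A_1,\beta_2]+[A_2,\beta_1],\\
\partial_1\beta_1+\partial_2\beta_2&=2V\xi-F-\sum_i\big(2w_i\beta_i+[A_i,\beta_i]\big).
\end{align*}
By (\ref{radial}) we have $|A|\leq C$, and therefore $|d\beta|+|d^*\beta|\leq C(|\beta|+\mu)$.

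The tangential component of $\beta$ vanishes on $\partial D$, because $\xi$ does. For such forms and $1<p<\infty$, the $L^p$ Gaffney inequality (see \cite{Sc95}) reads
\[
\|\beta\|_{W^{1,p}}\leq C_p\big(\|d\beta\|_{L^p}+\|d^*\beta\|_{L^p}+\|\beta\|_{L^p}\big).
\]
Taking $p=2$ and using $W^{1,2}\subset L^4$, we get $\|\beta\|_{L^4}\leq C\mu$. Taking $p=4$ and using $W^{1,4}\subset L^\infty$, we get $|\beta|\leq C\mu$. The lemma follows, since $|a|\leq|\beta|+2|dw||\xi|$. $\hfill\square$

\subsection{Proof of Theorem \ref{thm frame}}

Choose $m>0$ with $\sup_D|F|\leq m$, and let $C_0$ be as in Lemma \ref{lem sup}. Put
\[
C_1=\max\big\{1,\ C_0^2m,\ C_0m(2V_{\min})^{-1/2}\big\}.
\]
Fix $0<\tau<1/C_1$, so that $q=1-\tau+C_1\tau^2$ lies in $(0,1)$. Define a sequence of connections by
\[
\nabla^0=\nabla,\qquad a^k=a(\nabla^k),\qquad\nabla^{k+1}=\nabla^k+\tau a^k.
\]
By (\ref{curv change}) and Lemma \ref{lem linear}, their curvatures satisfy
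\[
F^{k+1}=(1-\tau)F^k+\tau^2[a_1^k,a_2^k].
\]
Suppose that $\sup|F^k|\leq m$. Then Lemmas \ref{lem linear} and \ref{lem sup} give
\begin{align*}
\sup|[a_1^k,a_2^k]|&\leq C_0^2m\sup|F^k|\leq C_1\sup|F^k|,\\
\|[a_1^k,a_2^k]\|_*&\leq(2V_{\min})^{-1/2}\sup|a^k|\,\|a^k\|\leq C_1\|F^k\|_*.
\end{align*}
By induction, we obtain for all $k$
\begin{equation}\label{decay}
\sup|F^k|\leq q^km,\qquad\|F^k\|_*\leq q^k\|F\|_*.
\end{equation}

Write $\nabla^k=\nabla+B^k$. Summing the steps with Lemma \ref{lem linear} and (\ref{decay}), we find
\[
\|B^k\|\leq\tau\sum_{l=0}^{k-1}\|F^l\|_*\leq\frac{\tau}{1-q}\|F\|_*=\frac{\|F\|_*}{1-C_1\tau}.
\]
Let $s_1,\dots,s_n$ be the radial frame of $\nabla^k$. Then $\nabla s_j=\nabla^ks_j-B^ks_j$ and $\sum_j|B^ks_j|^2=|B^k|^2$. Applying (\ref{radial}) to $\nabla^k$, we conclude that
\[
\Big(\sum_j\int_D\eta^2|\nabla s_j|^2\Big)^{1/2}\leq\frac{\|F\|_*}{1-C_1\tau}+\frac{r_0}2q^km\Big(\int_D\eta^2\Big)^{1/2}.
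\]
The theorem follows on choosing first $\tau$ small and then $k$ large. $\hfill\square$

\section{Proof of Theorems \ref{thm index} and \ref{thm main}}

\subsection{Elementary lemmas}

The first lemma provides the weight. Let $\rho_0=(1+|z|^2)^{-2}$.

\begin{lemma}\label{lem weight}
Let $V$ be a smooth function on $\mathbb C$ with $0<V\leq C\rho_0$. Define
\[
w(z)=-\frac1{2\pi}\int_{\mathbb C}\log|z-z'|\,V(z')\,dx'dy',\qquad\eta=e^w.
\]
Then $w$ is smooth, $-\Delta w=V$, and $w$ is bounded above by a constant depending only on $C$. For each $t>0$, the function $\zeta=(\eta-t)_+$ is Lipschitz, has compact support, and satisfies
\[
\int_{\mathbb C}|d\zeta|^2\leq\frac12\int_{\mathbb C}V\eta^2.
\]
\end{lemma}

\noindent\textit{Proof.} The equation and the smoothness of $w$ are standard. Only the region $|z-z'|<1$ contributes positively to $w(z)$, which gives the upper bound. The contribution of the region $|z'|\leq1$ tends to $-\infty$ as $z\to\infty$. So $w\to-\infty$, and $\zeta$ has compact support. Testing $-\Delta w=V$ with $(\eta^2-t^2)_+$ gives
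\[
\int_{\mathbb C}V(\eta^2-t^2)_+=2\int_{\{\eta>t\}}\eta^2|dw|^2=2\int_{\mathbb C}|d\zeta|^2,
\]
which implies the inequality. $\hfill\square$

\medskip
The second lemma is a variant of Berger's inequality.

\begin{lemma}\label{lem berger}
Let $T$ be an algebraic curvature tensor with nonnegative sectional curvature. For every orthonormal four-frame,
\begin{equation}\label{berger}
3|T_{1234}|\leq T_{1212}+T_{3434}+\frac12(T_{1313}+T_{1414}+T_{2323}+T_{2424}).
\end{equation}
In particular, if $Ric(T)\leq\rho$, then $3|T_{1234}|\leq T_{1212}+\rho$.
\end{lemma}

\noindent\textit{Proof.} Average the values of $T$ on the two simple bivectors $(e_1\pm e_3)\wedge(e_2\pm e_4)$. Do the same for $(e_1\pm e_4)\wedge(e_2\mp e_3)$. This gives
\begin{align*}
0&\leq T_{1212}+T_{3434}+T_{1414}+T_{2323}+2T_{1234}-2T_{1423},\\
0&\leq T_{1212}+T_{3434}+T_{1313}+T_{2424}+2T_{1234}-2T_{1342}.
\end{align*}
Add these inequalities and use the Bianchi identity $T_{1234}+T_{1342}+T_{1423}=0$. This bounds $-3T_{1234}$ by the right side of (\ref{berger}). Replacing $e_4$ by $-e_4$ gives the same bound for $3T_{1234}$.

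Finally, the right side of (\ref{berger}) is at most $T_{1212}+\frac12(Ric(T)_{33}+Ric(T)_{44})$. $\hfill\square$

\begin{lemma}\label{lem five}
Let $R$ be an algebraic curvature tensor on $\mathbb R^5$ with sectional curvature at most $1$ and $Ric\geq\frac73$. Then $Ric_{11}+Ric_{22}>\sqrt5\,|R(e_1,e_2)|$ for every orthonormal pair.
\end{lemma}

\noindent\textit{Proof.} Put $T_{ijkl}=\delta_{ik}\delta_{jl}-\delta_{il}\delta_{jk}-R_{ijkl}$. Then $T$ has nonnegative sectional curvature and $Ric(T)\leq\frac53$. Let $\sigma=T_{1212}\geq0$.

The two-form $T(e_1,e_2,\cdot,\cdot)$ has a null vector on the three-dimensional space $\{e_1,e_2\}^\perp$. We can therefore choose $e_3,e_4,e_5$ with $T_{1235}=T_{1245}=0$. Then
\[
|R(e_1,e_2)|^2=2(1-\sigma)^2+2\sum_{p=3}^5\big(T_{121p}^2+T_{122p}^2\big)+2T_{1234}^2.
\]
The form $T(e_1,\cdot,e_1,\cdot)$ is positive semidefinite, so
\[
\sum_{p=3}^5T_{121p}^2\leq\sigma\sum_{p=3}^5T_{1p1p}\leq\sigma\Big(\frac53-\sigma\Big).
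\]
The same bound holds for $\sum_{p=3}^5T_{122p}^2$. Together with Lemma \ref{lem berger}, this gives
\begin{align*}
|R(e_1,e_2)|^2&\leq2(1-\sigma)^2+4\sigma\Big(\frac53-\sigma\Big)+\frac29\Big(\sigma+\frac53\Big)^2\\
&=\frac{17}4-\frac{16}9\Big(\sigma-\frac{23}{24}\Big)^2.
\end{align*}
Since $Ric_{11}+Ric_{22}\geq\frac{14}3$ and $5\cdot\frac{17}4=\frac{85}4<\frac{196}9$, the lemma follows. $\hfill\square$

\begin{remark}\label{rem pic}
\rm We justify the claims about PIC made in the Introduction. In any dimension $n\geq4$, normalize $K_{\max}=1$, define $T$ as above, and suppose $Ric(T)\leq\rho$. Write $2h=T_{1313}+T_{1414}+T_{2323}+T_{2424}$. Then $h\leq\rho$, and both $T_{1212}$ and $T_{3434}$ are at most $\rho-h$. By (\ref{berger}), the isotropic curvature of $T$ is at most
\[
2h+\frac23(2\rho-h)\leq\frac83\rho.
\]
The isotropic curvature of $R$ equals $4$ minus that of $T$. Hence $R$ is PIC when $\rho<\frac32$, that is, when $Ric>n-\frac52$.

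Conversely, let $\omega=e^1\wedge e^3-e^2\wedge e^4$ and
\[
T_{ijkl}=t\,(\omega_{ik}\omega_{jl}-\omega_{il}\omega_{jk}+2\omega_{ij}\omega_{kl}),\qquad t>0.
\]
The corresponding tensor $R$ has $K_{\max}=1$, least Ricci curvature $n-1-3t$, and isotropic curvature $4-8t$ on the frame $\{e_1,e_2,e_3,e_4\}$. For $n=5$ and $\frac12<t<\frac8{15}$, it satisfies $Ric>\frac{12}5K_{\max}$ and has a negative isotropic curvature.
\end{remark}

\subsection{Proof of Theorem \ref{thm index}}

Let $u:S^2\to M$ be a nonconstant harmonic map. Let $E=u^*TM$, with the pulled-back connection and its curvature $F$. Let $\Lambda(z)$ be the sum of the $d$ smallest eigenvalues of the quadratic form
\[
J(v)=R(u_x,v,u_x,v)+R(u_y,v,u_y,v).
\]
By conformality, at each point $u_x=\lambda e_1$ and $u_y=\lambda e_2$ for some orthonormal pair and some $\lambda\geq0$. Thus
\[
\Lambda=\lambda^2\Lambda_d(e_1,e_2),\qquad|F|=\lambda^2|R(e_1,e_2)|.
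\]
Put $V_0=\Lambda/d$. Then $V_0\geq0$, $V_0\not\equiv0$, and $V_0/\rho_0$ extends continuously to $S^2$. The orthonormal pairs based on $u(S^2)$ form a compact set. So by (\ref{cond}) there is $\theta<1$ with
\[
|F|^2\leq\theta\,d\,V_0^2.
\]

We first choose the weight. For $0<\delta<1$, take a smooth function $V_\delta$ with
\[
V_0+\delta\rho_0\leq V_\delta\leq V_0+2\delta\rho_0,
\]
and let $\eta_\delta$ be the weight that Lemma \ref{lem weight} associates with it. Then
\[
\frac d2V_\delta+\frac{|F|^2}{2V_\delta}-\Lambda\leq-\frac{(1-\theta)d}2V_0+d\delta\rho_0.
\]
The functions $\eta_\delta$ are uniformly bounded. As $\delta\to0$, they converge pointwise to the positive function defined by the same formula from $V_0$. By dominated convergence, we can fix $\delta$ so small that $V=V_\delta$ and $\eta=\eta_\delta$ satisfy
\begin{equation}\label{negative}
\int_{\mathbb C}\eta^2\Big(\frac d2V+\frac{|F|^2}{2V}-\Lambda\Big)=-3c
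\end{equation}
for some $c>0$. Next, choose $t>0$ so small that $\zeta=(\eta-t)_+$ is not identically zero and satisfies
\[
\int_{\mathbb C}(\eta^2-\zeta^2)\Lambda\leq c.
\]

Let $D$ be a disc containing the support of $\zeta$ in its interior. Apply Theorem \ref{thm frame} on $D$ with $\varepsilon=c$ to obtain a frame $s_1,\dots,s_n$. For $v\in\mathbb R^n$, put $s_v=\sum_jv_js_j$. The sections $\zeta s_v$, extended by zero, form an $n$-dimensional space of Lipschitz sections over $S^2$.

If $|v|=1$, then $|s_v|=1$, and so $\langle\nabla s_v,s_v\rangle=0$. By (\ref{index form}),
\[
I(\zeta s_v)=\int_D\Big(|d\zeta|^2+\zeta^2|\nabla s_v|^2-\zeta^2J(s_v)\Big).
\]
Let $v^1,\dots,v^d$ be any orthonormal vectors in $\mathbb R^n$. At each point of $D$ we have
\[
\sum_{l=1}^d|\nabla s_{v^l}|^2\leq\sum_{j=1}^n|\nabla s_j|^2,\qquad\sum_{l=1}^dJ(s_{v^l})\geq\Lambda.
\]
Using $\zeta\leq\eta$, Lemma \ref{lem weight}, Theorem \ref{thm frame} and (\ref{negative}), we obtain
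\[
\sum_{l=1}^dI(\zeta s_{v^l})\leq\frac d2\int_{\mathbb C}V\eta^2+\Big(\int_{\mathbb C}\eta^2\frac{|F|^2}{2V}+c\Big)-\Big(\int_{\mathbb C}\eta^2\Lambda-c\Big)=-c<0.
\]
Hence the quadratic form $v\mapsto I(\zeta s_v)$ on $\mathbb R^n$ has at most $d-1$ nonnegative eigenvalues. The Morse index of $u$ is therefore at least $n-d+1$. $\hfill\square$

\subsection{Proof of Theorem \ref{thm main}}

Since $Ric>0$, the universal cover $\tilde M$ is compact by the theorem of Myers. At each point of $\tilde M$, divide the curvature tensor by $K_{\max}$ and apply Lemma \ref{lem five}. This shows that (\ref{cond}) holds with $n=d=5$. By Corollary \ref{cor homotopy}, $\pi_2(\tilde M)=0$.

The Hurewicz theorem gives $H_1(\tilde M;\mathbb Z)=H_2(\tilde M;\mathbb Z)=0$. Poincar\'e duality and the universal coefficient theorem then give $H_3(\tilde M;\mathbb Z)=H_4(\tilde M;\mathbb Z)=0$. Thus $\tilde M$ is a smooth homotopy five-sphere. Every such manifold is diffeomorphic to $S^5$ (\cite{Sm62}, \cite{KM63}). This proves Theorem \ref{thm main}. $\hfill\square$

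\end{document}
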